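# Chromatic splitting at large height

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$ and every $m$, we prove that the unit $L_mS_p\to L_mL_{K(n)}S$ has a retraction for all sufficiently large $n$. Hence the $p$-completion of a finite spectrum is a retract of the product of its $K(n)$-localizations. This was the main expected consequence of Hopkins' weak chromatic splitting conjecture, which is now known to be false. We also compute the mod $p$ cohomology of the Morava stabilizer group with Lubin–Tate coefficients in a range of degrees tending to infinity with the height, and prove Hopkins' vanishing conjecture in that range.

## 1. Introduction

Fix a prime $p$. Let $S$ be the $p$-local sphere, $S_p$ its completion, and $L_m$ localization at $E(m)$. The weak chromatic splitting conjecture [Ho] asserts that
$$L_{n-1}S_p\longrightarrow L_{n-1}L_{K(n)}S$$
has a retraction. It implies that, for finite $X$, the completion $X_p$ is a retract of $\prod_nL_{K(n)}X$. No map between finite spectra would then be lost on passing to the individual chromatic layers. This consequence, and the maps $L_{K(n+1)}X\to L_{K(n)}X$ that the conjecture would provide, motivate Torii's generalized Chern character [To].

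The best previous results are the following.

* Hovey proved that $BP_p$ splits off the product of its $K(n)$-localizations [Ho].
* The weak conjecture holds for $n\le2$ [SY, GHM, BGH]. The rational homotopy of $L_{K(n)}S$ is known for all $n$ [BSSW].
* Barthel, Mann, Ray, Schlank, Senger, Weinstein and Zhou proved the weak conjecture after $K(n-1)$-localization when $p-1\nmid n-1$ [BMR+].
* For $p>n+1$, OpenAI determined $L_{K(t)}L_{K(n)}S$ for $0<t<n$, and filtered $L_{n-1}L_{K(n)}S$ by the predicted pieces [O2].
* OpenAI disproved the strong conjecture at height three for $p\ge5$ [O3]. They disproved the weak conjecture at height $p$ for $p\ge5$, and at height $p+1$ for $p\ge7$ [O4].

At a fixed prime, none of these results gives a map from spheres of arbitrarily large height to a sphere of fixed positive height. The counterexamples close the proposed route to the product splitting. We show that the obstructions disappear when the two heights are far apart.

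**Theorem A.** *For every prime $p$ and every $m$ there is $N$ such that, for all $n\ge N$, the unit $L_mS_p\to L_mL_{K(n)}S$ has a retraction.*

**Corollary B.** *Let $X$ be a finite spectrum and $p$ any prime.*

1. *For every infinite set $I$ of positive integers, $X_p\to\prod_{n\in I}L_{K(n)}X$ has a retraction, natural in $X$.*
2. *For each $j$, the map $\pi_jX_p\to\pi_jL_{K(n)}X$ is injective for all large $n$.*
3. *For $m\geq 1$ and $n\ge N(p,m)$ there is a natural map $L_{K(n)}X\to L_{K(m)}X$ under $X$.*

We do not determine the least $N$, and we do not claim that the retractions are ring maps.

The algebraic reason for Theorem A is a stability theorem. Let $E_n$ be Morava $E$-theory and $\mathbb G_n$ the extended stabilizer group. Cohomology of profinite groups is always continuous. Let $\mathsf H^b$ be the stable value of $H^b(GL_r(\mathbb Z_p),\mathbb F_p)$ for $r\gg b$.

**Theorem C.** *Fix $p$ and $d$. For all large $n$, all $s\le d$ and all internal degrees $j$,*
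$$H^s(\mathbb G_n,\pi_jE_n/p)\cong\bigoplus_{a+b=s}\operatorname{Ext}^{a,j}_{BP_*BP}(BP_*,BP_*/p)\otimes\mathsf H^b .$$
*In the same range, $H^s(\mathbb G_n,W(\mathbb F_{p^n}))\to H^s(\mathbb G_n,\pi_0E_n)$ is an isomorphism.*

The last statement is Hopkins' vanishing conjecture in a stable range. That conjecture was known for $n\le2$ (see [BGH]), and up to bounded torsion for all $n$ [BSSW].

Both theorems come from a Lefschetz theorem. Let $k$ be a sufficiently large finite field, and let $\mathcal M=\mathcal M_n$ be the stack over $k$ of $p$-divisible groups of dimension one and height $n$. Its completion at its closed point is $[\operatorname{Spf}R/G]$, where $R=k[[u_1,\dots,u_{n-1}]]$ and $G$ is the small stabilizer group.

**Theorem D.** *For every $p$, every $n$ and every coherent sheaf $\mathcal F$ on $\mathcal M$, the map*
$$H^s(\mathcal M,\mathcal F)\longrightarrow H^s(G,\mathcal F(R))$$
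*is bijective for $s<n$ and injective for $s=n$.*

Theorem D replaces the stabilizer group by $\mathcal M$. The fibres of $\mathcal M$ over the stack of formal groups are classifying stacks of extensions of $GL_r(\mathbb Z_p)$, and classical homological stability applies to them.

**Sources of the method.** The moduli description in §3 is a variant of the characteristic $p$ two-tower isomorphism of [BMR+], and is related to [GIZ]. Section 4 proves a form of OpenAI's finiteness theorem [O1] for all coherent sheaves on $\mathcal M$. Compact supports on extension spaces, and the use of a Cartier transfer together with a top Koszul class, appear in [O1]. Deducing a Lefschetz theorem from Frobenius is in the spirit of [HaS]. Our proofs do not assume any result of [BMR+] or [O1–O4].

## 2. The stack of $p$-divisible groups

Fix $n$. Let $k$ have order $q=p^f$, with $f$ divisible by $1,\dots,n$. Let $H_t$ be the Honda $p$-divisible group of height $t$, on which $p=\mathrm{Fr}^t$. Its endomorphism ring is the maximal order $\mathcal O_{D_t}$ of a division algebra, with uniformizer $\mathrm{Fr}$. Thus $G=\mathcal O_{D_n}^\times$. Let $\mathfrak m$ be the maximal ideal of $R$.

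### Sheaves

The universal deformation gives an affine, faithfully flat map $\operatorname{Spec}R\to\mathcal M$. Indeed, its composite to each algebraic stack of truncated Barsotti–Tate groups is versal [Il, Théorème 4.4], hence flat. Flatness passes to the limit, and every geometric point $H_t\oplus(\mathbb Q_p/\mathbb Z_p)^{n-t}$ occurs over $R$.

Quasi-coherent sheaves on $\mathcal M$ are therefore comodules over a flat Hopf algebroid with base $R$. A sheaf $\mathcal F$ is *coherent* if $\mathcal F(R)$ is finitely generated. Every quasi-coherent sheaf is the union of its coherent subsheaves. Cohomology is computed by the cobar complex $\check C(\mathcal F)$, which is exact in $\mathcal F$ and commutes with filtered colimits.

Write $R\Gamma(G,\mathcal F)$ for $R\Gamma(G,\mathcal F(R))$. By Lubin–Tate theory this equals $R\Gamma(\mathcal M,\mathcal F)$ when $\mathcal F$ is $\mathfrak m$-power torsion. For coherent $\mathcal F$, completion at $\mathfrak m$ gives the map of Theorem D.

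### Strata

Let $Z_t\subset\mathcal M$ be defined by $u_1=\dots=u_{t-1}=0$, and put $R_t=R/(u_1,\dots,u_{t-1})$. Thus $Z_1=\mathcal M$ and $Z_n=BG$. When $t<n$ is fixed, write
$$Z=Z_t,\qquad x=u_t,\qquad r=n-t,\qquad e=r(t-1).$$

The open immersion $j:Z\setminus Z_{t+1}\to Z$ is affine. Over this open substack, the $p$-divisible group is an extension of an étale group by a form of $H_t$. It is therefore fpqc locally isomorphic to $\mathbb X=H_t\oplus(\mathbb Q_p/\mathbb Z_p)^r$. Hence $Z\setminus Z_{t+1}=B\Gamma$, where
$$\Gamma=J\ltimes T,\qquad J=\mathcal O_{D_t}^\times\times GL_r(\mathbb Z_p),\qquad T=\varprojlim_a H_t[p^a]^r .$$

For $t>1$, Cartier duality identifies representations of the group scheme $T$ with discrete modules over $k[[z_1,\dots,z_e]]$. For $t=1$, the group $T$ is linearly reductive. In both cases $H^i(T,V)$ vanishes for $i>e$ and is finite-dimensional when $V$ is. As a representation of $GL_r(\mathbb Z_p)$,
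$$H^*(T,k)=\textstyle\bigwedge^*(k^r\otimes k^{t-1}).\tag{2.1}$$

### Frobenius

Let $F$ denote the $q$-power Frobenius of any $k$-stack.

**Lemma 2.1.** *The square formed by $\operatorname{Spec}R_t\to Z_t$ and the two Frobenius maps is cartesian. Consequently $F_*$ is exact on $Z_t$, preserves coherence, and changes neither $\check C(\mathcal F)$ nor $R\Gamma(G,\mathcal F)$.*

*Proof.* By base change it suffices to treat $t=1$. Let $\mathcal G$ be the universal group over $R$. The fibre product classifies groups $\mathcal G'$ with an isomorphism $\mathcal G'^{(q)}\cong\mathcal G$. Taking the kernel of Verschiebung identifies it with the scheme of subgroups $D\subset\mathcal G[q]$ of order $q^{n-1}$ such that $\mathcal G[q]/D=(\mathcal G/D)[\mathrm{Fr}^f]$.

This scheme is projective over $R$ and has one point in each geometric fibre. So it is the spectrum of a finite local $R$-algebra. Its Artinian points are the deformations $\mathcal G'$ of $H_n$. It is therefore $\operatorname{Spec}R$, mapping to $\operatorname{Spec}R$ by $F$. ∎

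On $\Gamma$, Frobenius is the identity on $J$ and multiplication by $p^{f/t}$ on $T$. On representations, $F_*$ is induction along this injective homomorphism. For a representation $U$ of $J$ we obtain injections $U\to F_*U\to F_*^2U\to\cdots$, with union $U\otimes\mathcal O(T)$. In particular,
$$\mathcal O(\Gamma)=\bigcup_{K,a}F_*^a\,k^{J/K},\tag{2.2}$$
where $K$ runs over the open subgroups of $J$.

A *lattice* in a finite-dimensional representation $V$ of $\Gamma$ is a coherent subsheaf $L\subset j_*V$ with $L[1/x]=j_*V$. If $V$ is a representation of $J$, then $j_*V$ carries a semilinear map $F$, and we call $L$ *small* if $F(L)\subset xL$. For any lattice $L$, the lattice $x^aL$ is small when $a$ is large. The colimit $\varinjlim_F\check C(L)$ is independent of the small lattice $L$.

## 3. Cohomology after inverting Frobenius

Fix $t<n$.

**Theorem 3.1.** *There is a character $\chi:J\to k^\times$ such that, for every open $K\subset J$ and every small lattice $L$ in $k^{J/K}$,*
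$$H^s(Z,L)[1/F]\cong H^{s-r(t+2)}(K,\chi).$$
*These groups are finite, and they vanish for $s\le n$.*

The vanishing follows from the formula, since $r(t+2)-(n+1)=(r-1)(t+1)\ge0$. We prove the formula in five steps.

### Step 1. Infinite level

Let $\operatorname{Spec}A^\bullet$ be the Čech nerve of $\operatorname{Spec}R_t\to Z$. The quotient $\Gamma\to J$ defines a pro-étale $J$-torsor over $A^i[1/x]$. Let $A^i_\infty$ be the perfection of its coordinate ring. Let $P^i$ be the integral closure of $A^i$ in $A^i_\infty$, and put $I^i=x^{1/p^\infty}P^i$.

We have $\varinjlim_F\check C(L)=(I^\bullet)^K$. To see this, we may assume $L\cdot L\subset xL$. Elements of $L(A^i)$ are then integral and have $q$-th powers in $xL(A^i)$, which gives one inclusion. Conversely, the powers of an integral element lie in a finitely generated module. So a high Frobenius power of any element of $(I^i)^K$ comes from $L(A^i)$.

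Also $H^{>0}(K,I^i)=0$. At each finite Galois level, étaleness provides an integral element whose trace is a power of $x$. Taking $p$-th roots shows that every $x^{1/p^a}$ kills the higher cohomology. But every cocycle is some $x^{1/p^a}$ times another cocycle.

It thus suffices to prove that $H^*(I^\bullet)$ is one-dimensional and lies in degree $r(t+2)$.

### Step 2. Passage to perfectoid spaces

Let $C=\mathbb C_p^\flat\supset k$, and choose $\varpi$ with $\mathcal O_C/\varpi=\mathcal O_{\mathbb C_p}/p$. For a v-stack over $C$, or a pair of them, $R\Gamma(-)$ will mean v-cohomology with coefficients in $\mathcal O^+/\varpi$, regarded as a complex of almost modules. On an affinoid perfectoid $\operatorname{Spa}(B,B^+)$ it is $B^\circ/\varpi$ [S2, §8].

The functor $\operatorname{Spa}(B,B^+)\mapsto\operatorname{Hom}_k(P^i,B^\circ)$ is represented by an affinoid perfectoid $D^i$. Its ring is $(P^i\otimes_k\mathcal O_C)^\wedge[1/\varpi]$, with the minimal ring of integral elements. Hence $R\Gamma(D^i)=P^i\otimes_k\mathcal O_C/\varpi$.

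Real-valued functions below are evaluated at rank one generalizations. Define a continuous function $\lambda:|D^i|\to[0,\infty]$ by $|x|=|\varpi|^\lambda$. It is unchanged when $x$ is multiplied by a unit of $P^i$, so it is compatible with the simplicial maps.

The open sets $\{\lambda>a\}$ are interleaved with the rational subsets $\{|x|\le|\varpi^a|\}$. The integral functions on the latter are obtained, up to almost isomorphism, by adjoining $(x/\varpi^a)^{1/p^\infty}$ and completing. Thus
$$\varinjlim_aR\Gamma(\{\lambda>a\})=(P^i/I^i)\otimes_k\mathcal O_C/\varpi .$$
Put $Y^i=\{x\ne0\}\subset D^i$. Excision gives
$$I^i\otimes_k\mathcal O_C/\varpi=\varinjlim_aR\Gamma(Y^i,\{\lambda>a\}).\tag{3.1}$$

Let $\mathcal Y(B,B^+)$ be the set of isomorphism classes of pairs $(\mathcal G,\iota)$, with $\mathcal G\in Z(B^\circ)$ and $\iota:\mathcal G_B\cong\mathbb X_B$. Such pairs have no nontrivial automorphisms. The ring $B^\circ$ is integrally closed in $B$, and the connected–étale sequence splits uniquely over the perfect ring $B$. Therefore $Y^\bullet$ is the Čech nerve of the map of presheaves $Y^0\to\mathcal Y$.

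### Step 3. Extensions of vector bundles

We use the following facts about the Fargues–Fontaine curve [FF; FS, Chapter II]. Throughout, $C'$ denotes a complete algebraically closed extension of $C$.

**(a)** Dieudonné theory gives a covariant functor $\mathcal E$ from $p$-divisible groups over $B^\circ$ to vector bundles on the relative curve. It satisfies $\mathcal E(H_t)=\mathcal O(1/t)$ and $\mathcal E(\mathbb Q_p/\mathbb Z_p)=\mathcal O$. Over $\mathcal O_{C'}$ it depends only on the reduction modulo $\varpi$ up to isogeny, and $H^0(\mathcal E(\mathcal G))$ is the universal cover $\widetilde{\mathcal G}(\mathcal O_{C'})$ [SW].

**(b)** The v-sheaf $\mathcal B$ of extensions of $\mathcal O(1/t)$ by $\mathcal O^r$ is separated, and $\mathbb Q_p$-linearly
$$\mathcal B\cong(\mathbb A^r_{\mathbb C_p})^\diamond/\Lambda,\qquad\Lambda=\mathbb Q_{p^t}^{\,r}.$$
This comes from the sequence $0\to\mathcal O(-1)\to\mathcal O\to\mathbb C_p\to0$ on the curve for the unramified field $\mathbb Q_{p^t}$ [FS, §II.2].

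**(c)** The Lubin–Tate formal scheme with infinite Drinfeld level structure is the pullback of its height one analogue along the alternating determinant map on $\widetilde H_n^{\,n}$ [We, Theorem 2.7.3].

In characteristic $p$, fact (c) says that the $\mathcal O_{C'}$-points at infinite level are the $n$-tuples of determinant zero. A Drinfeld structure over $\mathcal O_{C'}$ is a surjection from $\mathbb Z_p^n$ onto the Tate module of the generic fibre. Padding a tuple with zeros gives:

**(c′)** Any $r<n$ independent elements of $\widetilde H_n(\mathcal O_{C'})$ form a basis of the Tate module of a unique deformation of $H_n$ over $\mathcal O_{C'}$.

Let $(\mathcal G,\iota)\in\mathcal Y(B,B^+)$. Over $B$ we have maps
$$(\mathbb Q_p/\mathbb Z_p)^r\xrightarrow{\ \alpha\ }\mathcal G\xrightarrow{\ \beta\ }H_t,\qquad\beta\alpha=0 .$$
Both extend over $B^\circ$. For $\alpha$, this holds because $\mathcal G[p^a]$ is finite. For $\beta$, write $p=V'\circ\mathrm{Fr}^t$ on $\mathcal G$. Then $\beta V'=\beta^{(p^t)}$. Pull back the coordinate of $H_t$ along $\beta$ and expand it in a local basis of $\mathcal O(\mathcal G[p^a])$. Its coefficients satisfy equations $b_i^{p^t}=\sum_la_{il}b_l$ with $a_{il}\in B^\circ$, so they are integral.

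We claim that the resulting sequence is exact:
$$0\to\mathcal O^r\xrightarrow{\ \alpha\ }\mathcal E(\mathcal G)\xrightarrow{\ \beta\ }\mathcal O(1/t)\to0 .\tag{3.2}$$
This can be checked at geometric points. Over $\mathcal O_{C'}$, the identity component $\mathcal G^0$ is a deformation of some $H_{t'}$, so $\mathcal E(\mathcal G^0)=\mathcal O(1/t')$. The map $\beta$ is nonzero on this bundle. Its image has positive degree, so by stability it is all of $\mathcal O(1/t)$.

The kernel in $\mathcal O(1/t')$ has degree zero and no subbundle of positive degree, so it is trivial. The full kernel of $\beta$ is an extension of trivial bundles, hence trivial of rank $r$. Since $\alpha$ is injective on global sections, it is an isomorphism onto this kernel. This proves the claim, and (3.2) defines a map $h:\mathcal Y\to\mathcal B$.

**Lemma 3.2.** *The map $h$ is bijective on $C'$-points. The induced function $\lambda$ on $|\mathcal B|$ vanishes only at the origin, and satisfies $\lambda(p^{-1}b)=p^t\lambda(b)$.*

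*Proof.* Given $(\mathcal G,\iota)$, the Tate module of $\mathcal G^0_{C'}$ is a direct summand $M_0\subset\mathbb Z_p^r$. Any complement $M_1$ gives a decomposition $\mathcal G=\mathcal G^0\oplus(M_1\otimes\mathbb Q_p/\mathbb Z_p)$ compatible with $\alpha$ and $\beta$. So $h(\mathcal G)=(h(\mathcal G^0),0)$.

The components of $h(\mathcal G^0)$ in $\operatorname{Ext}^1(\mathcal O(1/t),\mathcal O)$ are $\mathbb Q_p$-independent, because $\mathcal O(1/t')$ has no nonzero map to $\mathcal O$. Thus $M_0$ is the smallest summand with $h(\mathcal G)\in M_0\otimes\operatorname{Ext}^1(\mathcal O(1/t),\mathcal O)$. It therefore suffices to prove, for every $r\ge0$ and $n=t+r$, that an independent $r$-tuple has a unique connected preimage.

The extension defined by an independent tuple has nonnegative slopes, degree one, and no quotient $\mathcal O$. So we may identify it with $\mathcal O(1/n)$, and we obtain maps $(\alpha,\beta)$. For connected $\mathcal G$, isomorphisms $\mathcal O(1/n)\cong\mathcal E(\mathcal G)$ correspond to quasi-isogenies $\rho:H_n\dashrightarrow\mathcal G$ modulo $\varpi$. We must show that exactly one triple $(\mathcal G,\rho,\iota)$ induces $(\alpha,\beta)$.

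By (c′), exactly one pair $(\mathcal G,\rho)$ with $\rho$ of height zero has $\alpha$ as a basis of its Tate module. The unique such pair of height $i\in\mathbb Z$ is then $(\mathcal G^{(p^i)},\mathrm{Fr}^i\rho)$. For each pair, the choices of $\iota$ extending $\alpha$ form an $\mathcal O_{D_t}^\times$-torsor. Frobenius twisting multiplies the induced surjection onto $\mathcal O(1/t)$ by the uniformizer of $D_t$. Since the surjections with kernel $\alpha(\mathcal O^r)$ form a $D_t^\times$-torsor, each occurs exactly once.

Twisting $t$ times replaces $x$ by $x^{p^t}$ and $\beta$ by $p\beta$, hence $b$ by $p^{-1}b$. Finally, $\lambda=0$ means that $\mathcal G^0$ has height $t$, that is, $M_0=0$. ∎

### Step 4. Descent

Let $\delta:|\mathcal B|\to[0,\infty)$ be the distance to $\Lambda$ in the presentation (b). It is continuous, vanishes only at the origin, and satisfies $\delta(p^{-1}b)=p\,\delta(b)$.

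The map $h:Y^0\to\mathcal B$ is surjective on points. This follows from Lemma 3.2 and faithful flatness of $\operatorname{Spec}R_t\to Z$, which lets us lift any $\mathcal O_{C'}$-point after enlarging $C'$. Here and below, the points of our sheaves on $\operatorname{Spa}(C',C'^+)$ do not depend on $C'^+$.

The subset $\{1\le\lambda\le p^t\}$ of $|\mathcal B|$ misses the origin and is the image of a quasi-compact subset of $Y^0$. So $\delta$ is bounded above and below on it by positive constants. By homogeneity there is $c>0$ with
$$c^{-1}\delta^t\le\lambda\le c\,\delta^t .\tag{3.3}$$

The preimage of a quasi-compact subset of $\mathcal B$ therefore lies in a rational subset $\{|x|\ge|\varpi^a|\}$. As $\mathcal B$ is quasi-separated, $h$ is quasi-compact. Being surjective on points, it is a v-cover [S2, Lemma 12.11].

The map $Y^1\to Y^0\times_{\mathcal B}Y^0$ is quasi-compact and quasi-separated, since both sides are so over $Y^0$. It is bijective on geometric points by Lemma 3.2, so it is an isomorphism [S2, Lemma 12.5]. Hence $Y^\bullet$ is the Čech nerve of $h$.

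Now totalize (3.1). Totalization commutes with filtered colimits of complexes in nonnegative degrees. Using (3.3), we obtain
$$I^\bullet\otimes_k\mathcal O_C/\varpi\simeq\varinjlim_iR\Gamma(\mathcal B,\{\delta>p^i\}).\tag{3.4}$$

### Step 5. The computation

Put $\Lambda_i=p^{-i}\mathbb Z_{p^t}^{\,r}$. For $l\ge i$ let
$$\mathcal K_{i,l}=R\Gamma\big(\mathbb A^r/\Lambda_i,\ \{|z|>p^l\}/\Lambda_i\big).$$
These form a direct system, by enlarging supports in $l$ and by the trace of a finite étale cover in $i$.

We have $\{\delta<p^{i+1}\}=\{|z|<p^{i+1}\}/\Lambda_i$. Excision therefore identifies the $i$-th term of (3.4) with $\mathcal K_{i,i}$. The transition maps agree, because the cover $\mathbb A^r/\Lambda_i\to\mathbb A^r/\Lambda_{i+1}$ is an open immersion near the support $\{|z|\le p^i\}/\Lambda_i$. So (3.4) is $\varinjlim_i\varinjlim_l\mathcal K_{i,l}$.

For the inner colimit, use excision to replace $\mathbb A^r$ by $\mathbb P^r$. The neighbourhoods of the hyperplane at infinity that occur are interleaved with quasi-compact ones. Hence
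$$\varinjlim_l\mathcal K_{i,l}=R\Gamma\big(\Lambda_i,R\Gamma(\mathbb P^r,\mathbb P^{r-1})\big)=R\Gamma(\Lambda_i,\mathcal O_C/\varpi)[-2r].$$
The last equality is the primitive comparison theorem [S1, Theorem 5.1]: for a proper smooth variety, $R\Gamma(-)$ is $R\Gamma_{\text{ét}}(-,\mathbb F_p)\otimes\mathcal O_C/\varpi$. Translations act trivially on the étale cohomology of $\mathbb P^r$.

The transition maps in $i$ are corestrictions for $p\mathbb Z_p^{rt}\subset\mathbb Z_p^{rt}$. They are Poincaré dual to restrictions, so they vanish below degree $rt$ and are bijective in degree $rt$. Thus (3.4) is $\mathcal O_C/\varpi$, placed in degree $rt+2r$. It follows that $H^*(I^\bullet)$ is one-dimensional and lies in that degree. This proves Theorem 3.1. ∎

## 4. Finiteness

**Proposition 4.1.** *For coherent $\mathcal F$ on $\mathcal M$, every $H^s(\mathcal M,\mathcal F)$ is finite.*

*Proof.* We treat sheaves on $Z_t$ by descending induction on $t$. The case $t=n$ holds because $G$ is a compact $p$-adic Lie group [La]. Let $t<n$. By induction, coherent sheaves on $Z$ killed by a power of $x$ have finite cohomology groups.

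**Choice of level.** The representation $F_*k=\mathcal O(T/FT)$ has one-dimensional $T$-coinvariants. Let $\gamma:F_*k\to k$ be the quotient map. By Shapiro's lemma it induces an endomorphism of the line $H^e(T,k)$. This endomorphism is surjective, since $H^{e+1}(T,-)=0$. Scale $\gamma$ to make it the identity.

We have $H^e(T,k)=\varinjlim_KH^e(K\ltimes T,k)$. So we can choose an open pro-$p$ subgroup $K\subset J$, and put $\Gamma'=K\ltimes T$, such that:

* $\gamma$ is $\Gamma'$-equivariant;
* a generator of $H^e(T,k)$ extends to $\epsilon\in H^e(\Gamma',k)$, and $\gamma\epsilon=\epsilon$.

Let $j':B\Gamma'\to Z$ be the natural affine map. Choose a lattice $L\subset j'_*k=j_*k^{J/K}$ with $L\cdot L\subset xL$, and put $W^i=H^i(Z,L)$. By Theorem 3.1, the $F$-power torsion in $W^i$ has finite codimension.

**Working modulo finite groups.** The functor $W\mapsto W^{**}/W$ on $k$-vector spaces is exact, and it vanishes precisely on the finite-dimensional ones. Extend the exact functor $\mathcal F\mapsto\check C(\mathcal F)^{**}/\check C(\mathcal F)$ from coherent to quasi-coherent sheaves by filtered colimits. For a representation $V$ of $\Gamma'$, or a bounded below complex of them, let $\Psi(V)$ be its value on $j'_*V$. Write $\Psi^i=H^i\Psi$.

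By induction, for finite-dimensional $V$ we have $\Psi^i(V)=W^{**}/W$, where $W$ is $H^i$ of any lattice in $j'_*V$. It suffices to prove $\Psi=0$. Indeed, every representation of $\Gamma$ embeds in one induced from $\Gamma'$, and dimension shifting then applies.

For a complex $U$ of representations of $K$, Frobenius acts naturally on $\Psi(U)$. Put
$$\Theta^i(U)=\Psi^i(U)[1/F]=\Psi^i(U\otimes\mathcal O(T)).$$

**Claim 1.** *The map $\epsilon:\Psi^i(k)\to\Psi^{i+e}(k)$ is zero.*

On the sheaf of algebras $j'_*k$ we have $\gamma(b^qc)=b\gamma(c)$. Hence $L'=x^{-a}L$ is $\gamma$-stable for large $a$. Enlarging $a$, we may lift $\epsilon$ to $H^e(Z,L')$ so that $\gamma\epsilon=\epsilon$ holds there. For $w\in W^i$ and every $N$,
$$w\cup\epsilon=\gamma^N(F^Nw\cup\epsilon)\quad\text{in }H^{i+e}(Z,L').$$
So cup product with $\epsilon$ kills the $F$-power torsion, and therefore has finite rank. This proves Claim 1.

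Call a $k[F]$-module $W$ *tame* if $F^NW$ is Artinian for some $N$. Tame modules are closed under submodules, quotients and extensions. If $W$ is tame and $N$ is large, then $F$ is surjective with finite kernel on $F^NW$. Thus $W^{**}/W$ is canonically the sum of a part where $F$ is nilpotent and a part where $F$ is bijective.

**Claim 2.** *Every $W^i$ is tame, and there are natural isomorphisms*
$$\Theta^i(R\Gamma(T,V))\cong\Psi^i(V).\tag{4.1}$$

Suppose that $W^i$ is tame for $i<i_0$. Let $U$ be a bounded complex of finite-dimensional representations of $K$ in nonnegative degrees. Choose a complex of small lattices in it. Since $K$ is pro-$p$, this complex has a finite filtration by small lattices in $j'_*k$, placed in nonnegative degrees. Its hypercohomology is therefore tame below degree $i_0$. The bijective part gives a natural section $\Theta^i(U)\to\Psi^i(U)$ for $i<i_0$.

Apply this to $U=R\Gamma(T,V)$, with $V$ finite-dimensional, and compose with the counit $R\Gamma(T,V)\to V$. This defines the map (4.1) for $i<i_0$. It is compatible with connecting maps, and extends to all representations by filtered colimits.

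For $V=U\otimes\mathcal O(T)$, with $U$ a representation of $K$, both sides of (4.1) are $\Theta^i(U)$ and the map is the identity. Every representation embeds in one of this form. Dimension shifting shows that (4.1) is bijective for $i<i_0$.

The kernel of $F^N$ on $\Psi^{i_0}(k)$ is the image of $\Psi^{i_0-1}(F_*^Nk/k)$. The complex
$$R\Gamma(T,\mathcal O(T)/k)=\varinjlim_NR\Gamma(T,F_*^Nk/k)$$
has finite-dimensional total cohomology. Maps out of such a complex of $K$-representations commute with uniformly bounded below filtered colimits. So its identity factors through some finite stage $N$.

By (4.1), the map $\Psi^{i_0-1}(F_*^Nk/k)\to\Psi^{i_0-1}(\mathcal O(T)/k)$ is then surjective. Hence $\ker F^N=\ker F^{N+1}$ on $\Psi^{i_0}(k)$. Equivalently, $F$ has finite kernel on $F^NW^{i_0}$. The $F$-power torsion of this module has finite codimension, so the module is Artinian. This completes the induction and proves Claim 2. The construction of (4.1) now applies to all bounded complexes of finite-dimensional representations, and is natural in the derived category.

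**Conclusion.** The composite
$$k\to R\Gamma(T,k)\xrightarrow{\ \epsilon\ }R\Gamma(T,k)[e]\to H^e(T,k)$$
is an isomorphism. By Claims 1 and 2, $\Theta^i$ sends the middle arrow to zero. So $\Theta^i(k)=0$ for all $i$. Since $K$ is pro-$p$, all the functors $\Theta^i$ vanish, and (4.1) gives $\Psi=0$. ∎

**Lemma 4.2.** *For coherent $\mathcal F$, every $H^s(G,R\Gamma_{\mathfrak m}\mathcal F)$ is finite.*

*Proof.* We use induction on $n$. Local cohomology gives $\mathcal F$ a finite filtration with graded pieces $R\Gamma_{\mathfrak m}\mathcal F$ and $\mathcal F_t=(R\Gamma_{Z_t}\mathcal F)[1/u_t]$ for $t<n$. By Proposition 4.1, it suffices to show that each $\mathcal F_t$ has finite cohomology groups.

Let $\mathcal H$ be the universal group on $\mathcal M_t$, and put $\Gamma_{\mathcal H}=GL_r(\mathbb Z_p)\ltimes\varprojlim_a\mathcal H[p^a]^r$. The group $\mathcal H\oplus(\mathbb Q_p/\mathbb Z_p)^r$ defines a map $i:B_{\mathcal M_t}\Gamma_{\mathcal H}\to\mathcal M$. The connected–étale sequence persists over nilpotent thickenings. So $i$ identifies the infinitesimal neighbourhoods of the two height $t$ loci, and
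$$R\Gamma(\mathcal M,\mathcal F_t)=R\Gamma\big(\mathcal M_t,\ R\Gamma_{\mathfrak m}R\Gamma(\Gamma_{\mathcal H},Li^*\mathcal F)\big).$$
On the right, $\mathfrak m$ refers to the closed point of $\mathcal M_t$.

Since $R$ is regular, $Li^*\mathcal F$ is a perfect complex. By induction it remains to see that $H^b(\Gamma_{\mathcal H},-)$ preserves coherence. For $t=1$, the Tate module is linearly reductive. For $t>1$, work over the height $t$ Lubin–Tate ring $R'$. Representations of $\mathcal H[p^a]^r$ are modules over $R'[[z_1,\dots,z_e]]/\mathfrak a_a$, where $\mathfrak a_a$ is generated by a regular sequence and $\mathfrak a_{a+1}\subset\mathfrak a_a^2$. By change of rings, the colimit over $a$ of their cohomology is Koszul cohomology on $z_1,\dots,z_e$. This preserves finite generation. So does cohomology of $GL_r(\mathbb Z_p)$ [La]. ∎

**Proposition 4.3.** *For coherent $\mathcal F$, every $H^s(G,\mathcal F)$ is finite.*

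*Proof.* By the Kodaira–Spencer isomorphism, $\Omega^{n-1}_{R/k}$ comes from a line bundle on $\mathcal M$. By local duality, the Pontryagin dual $Y$ of $\mathcal F(R)$ is $R\Gamma_{\mathfrak m}R\mathcal Hom(\mathcal F,\Omega^{n-1}[n-1])$. So $H^s(G,Y)$ is finite for all $s$, by Lemma 4.2. We must dualize, allowing for $p$-torsion in $G$.

As $G$ lies in a division algebra, it has no subgroup $(\mathbb Z/p)^2$. Hence $H^*(G,k)$ is Noetherian of Krull dimension at most one [Qu, §13]. For finite $U$, the module $H^*(G,U)$ is finitely generated over it. There is thus a class $b$ of positive even degree that acts bijectively on $H^*(G,U)$ in high degrees, for each of the finitely many simple modules $U$. By extensions and colimits, this holds for all discrete $k[G]$-modules, with a uniform bound.

Choose a uniform open normal subgroup $G'$ such that $b$ is inflated from $Q=G/G'$. Put $X=R\Gamma(G',Y)$, a bounded complex of $k[Q]$-modules. The cone of $b$ on $X$ has finite injective dimension, so its Tate cohomology vanishes. Hence $\widehat H^*(Q,X)$ is periodic. It agrees with $H^*(G,Y)$ in high degrees, so it is finite in every degree. The norm sequence shows that $H_*(Q,X)$ is also finite in every degree.

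Poincaré duality for $G'$ [La] identifies the dual of $X$ with $R\Gamma(G',\mathcal F)[n^2]$. This is $Q$-equivariant, because the adjoint action of $G$ has determinant one. So $H^*(G,\mathcal F)$ is, up to a shift, dual to $H_*(Q,X)$. ∎

## 5. Proof of Theorem D

Let $\Delta(\mathcal F)$ be the fibre of $R\Gamma(\mathcal M,\mathcal F)\to R\Gamma(G,\mathcal F)$. We prove that $H^s\Delta(\mathcal F)=0$ for $s\le n$ and $\mathcal F$ coherent on $Z_t$, by descending induction on $t$. For $t=n$ we have $\Delta=0$.

Let $t<n$. The claim holds for sheaves killed by a power of $x$, so it suffices to treat lattices. For the same reason, when $s\le n$ the group $H^s\Delta(L)$ depends only on the representation $V$ in which $L$ is a lattice. Call it $\Delta^s(V)$.

Suppose that $s\le n$ is minimal with $\Delta^s\ne0$. Then $\Delta^s$ is left exact. Put $U=k^{J/K}$. Since $U\to F_*U$ is injective, Lemma 2.1 shows that $F$ is injective on $\Delta^s(U)$.

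For a small lattice $L$ in $U$ there is an $F$-equivariant exact sequence
$$H^{s-1}(G,L)\to\Delta^s(U)\to H^s(Z,L).$$
The right term vanishes after inverting $F$, by Theorem 3.1. The groups $H^{s-1}(G,x^aL)$ are finite by Proposition 4.3, and their inverse limit is zero because $\bigcap_ax^aL(R)=0$. So $H^{s-1}(G,x^aL)\to H^{s-1}(G,L)$ is zero for large $a$. A high power of $F$ factors through this map. Hence the left term also vanishes after inverting $F$.

Since $F$ is injective on $\Delta^s(U)$, we conclude that $\Delta^s(U)=0$. Then $\Delta^s(F_*^aU)=0$ for all $a$. By (2.2), every finite-dimensional representation embeds in a finite sum of such representations. Left exactness gives $\Delta^s=0$, a contradiction. ∎

## 6. Stability

**Lemma 6.1.** *For each $d$ there is $r(d)$ such that, for $r\ge r'\ge r(d)$, all $t$, and $s\le d$, restriction is an isomorphism*
$$H^s(GL_r(\mathbb Z_p)\ltimes T,k)\xrightarrow{\ \sim\ }H^s(GL_{r'}(\mathbb Z_p),k)=\mathsf H^s\otimes k .$$

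*Proof.* Let $A=\mathbb Z/p^i$, and let $\Phi$ be a functor of degree at most $b$ on finite free $A$-modules. By van der Kallen's theorem [vdK; see also RW], $H_s(GL_r(A),\Phi(A^r))$ is independent of $r$ once $r$ exceeds a bound depending only on $s$ and $b$. The bound is independent of $i$, since $A$ is local. By Betley's theorem [Be], the stable value is zero if $\Phi(0)=0$.

Apply this to $\Phi(M)=\bigwedge^b(M\otimes\mathbb F_p^{t-1})$. Dualize, use the inverse transpose automorphism of $GL_r$, and take the colimit over $i$. For $b=0$ this gives stability of $H^s(GL_r(\mathbb Z_p),k)$. For $b>0$, by (2.1), it gives $H^s(GL_r(\mathbb Z_p),H^b(T,k))=0$ when $r$ is large in terms of $s$ and $b$. The Hochschild–Serre spectral sequence finishes the proof. ∎

Let $E_n^\bullet=L_{K(n)}E_n^{\wedge\bullet+1}$. Its terms are Landweber exact, and $\pi_*E_n^s$ is the ring of continuous functions $\mathbb G_n^s\to\pi_*E_n$ [DH]. Let $\mathbb A_n=BP_*E_n^\bullet$, regarded as a cochain complex of comodules. For a comodule $\mathcal V$ that is finite free over $BP_*$,
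$$R\operatorname{Hom}_{BP_*BP}(BP_*,\mathcal V\otimes\mathbb A_n/p)=R\Gamma(\mathbb G_n,\mathcal V\otimes_{BP_*}\pi_*E_n/p).\tag{6.1}$$

**Proposition 6.2.** *Given $d$, for all large $n$,*
$$\tau^{\le d}(\mathbb A_n/p)\simeq\bigoplus_{s\le d}\mathsf H^s\otimes BP_*/p\,[-s].$$

*Proof.* Put $m=d+3$ and assume $n\ge m+r(d+1)$. Let $\mathcal N$ be the stack of formal groups over $k$. Its quasi-coherent sheaves are the even comodules over $k\otimes BP_*BP/p$. Let $\pi:\mathcal M\to\mathcal N$ be the natural map. By Landweber's theorem $\operatorname{Spec}R\to\mathcal N$ is flat. So the Čech nerve represents $R\pi_*\mathcal O$ by a complex of flat sheaves in nonnegative degrees.

*Reduction to $\mathcal M$.* By Galois descent, $k\otimes\mathbb A_n/p$ is the pushforward to $\mathcal N$ of the structure sheaf of $\operatorname{Spec}C^{\mathrm{cts}}(G^\bullet,R)$. This gives a map $R\pi_*\mathcal O\to k\otimes\mathbb A_n/p$. Let $\mathcal D$ be its fibre. By Theorem D, $H^s(\mathcal N,\mathcal V\otimes\mathcal D)=0$ for $s\le n$ and every vector bundle $\mathcal V$. The comodule $BP_*BP$ is a filtered colimit of finite free ones, so $\mathcal H^s(\mathcal D)=0$ for $s\le n$. Thus
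$$R^s\pi_*\mathcal O\cong k\otimes\mathcal H^s(\mathbb A_n/p)\qquad(s<n).$$

*Heights at most $m$.* Let $\mathcal G'$ be the universal group over the height $m$ ring $R'=k[[u_1,\dots,u_{m-1}]]$. The map $\operatorname{Spec}R'\to\mathcal N^{\le m}$ is faithfully flat. The action of $GL_{n-m}(\mathbb Z_p)$ on $\mathcal G'\oplus(\mathbb Q_p/\mathbb Z_p)^{n-m}$ gives a map
$$c:(R\pi_*\mathcal O)(R')\to R'\otimes R\Gamma(GL_{n-m}(\mathbb Z_p),\mathbb F_p).$$

Since $R'$ is regular, both sides commute with derived base change to geometric points. At a point of height $t$, the fibre of $\pi$ is $B(GL_{n-t}(\mathbb Z_p)\ltimes T)$, and $c$ is the restriction map of Lemma 6.1. So every derived fibre of $\operatorname{fib}(c)$ lies in degrees $\ge d+2$.

The same bound holds for $\operatorname{fib}(c)$ itself. To see this, localize at an associated prime $\mathfrak p$ of its lowest cohomology module, and use $R\operatorname{Hom}(\kappa(\mathfrak p),-)\simeq\kappa(\mathfrak p)\otimes^L(-)[-\operatorname{ht}\mathfrak p]$. Hence $c$ trivializes $R^s\pi_*\mathcal O$ over $R'$ for $s\le d$.

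This trivialization descends to $\mathcal N^{\le m}$. By flatness, compatibility with the descent data can be checked after inverting $v_1$. On the height one locus of $\mathcal N$, the group $\widehat{\mathcal G}\oplus(\mathbb Q_p/\mathbb Z_p)^{n-1}$ already defines a map $R^s\pi_*\mathcal O\to\mathsf H^s\otimes\mathcal O$. Its pullback to $R'[1/u_1]$ equals $c$, since the two agree at the geometric generic point, where $\mathcal G'$ splits.

*All heights.* Local cohomology along $(v_1,\dots,v_m)$ of $\mathcal O$ and of $R\pi_*\mathcal O$ lies in degrees $\ge m$, by flatness. Let $s\le d$, and suppose that $R^{s'}\pi_*\mathcal O\cong\mathsf H^{s'}\otimes\mathcal O$ for $s'<s$. The local cohomology of $\tau^{\ge s}R\pi_*\mathcal O$ then lies in degrees $\ge m-1\ge s+2$. So $R^s\pi_*\mathcal O$ has no local cohomology in degrees $0$ and $1$. It is therefore the pushforward of its restriction to $\mathcal N^{\le m}$, which is $\mathsf H^s\otimes\mathcal O$.

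*Conclusion.* A mod $p$ comodule is a sum of copies of $BP_*/p$ exactly when it is freely generated by its primitives of degree zero. This condition descends from $k$ to $\mathbb F_p$. The Postnikov tower splits because $H^i(\mathcal N,\mathcal O)=k\otimes\operatorname{Ext}^{i,0}_{BP_*BP}(BP_*,BP_*/p)$ vanishes for $i>0$. ∎

**Proof of Theorem C.** The formula follows from Proposition 6.2 and (6.1).

The proof above also shows that restriction to $BGL_{n-m}(\mathbb Z_p)$ gives an isomorphism $H^s(\mathcal M,\mathcal O)\cong\mathsf H^s\otimes k$ for $s\le d$. It commutes with $F$, which is the identity on the target. By Theorem D, $F$ is the identity on $H^s(G,R)=H^s(G,k)\oplus H^s(G,\mathfrak m)$. But $F$ is nilpotent on the finite group $H^s(G,\mathfrak m)$, as in §5. So $H^s(G,\mathfrak m)=0$ for $s\le d$.

By Galois descent, the torsion-free compact module $\pi_0E_n/W(\mathbb F_{p^n})$ has no mod $p$ cohomology over $\mathbb G_n$ in these degrees. By Nakayama's lemma it has no integral cohomology in these degrees either. ∎

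## 7. The retractions

For $a\ge1$, let $P_a=E_1\times\dots\times E_a$ and
$$M_a=\big(\operatorname{Tot}_aP_a^{\wedge\bullet+1}\big)^\wedge_p .$$
The projections $P_{a+1}\to P_a$ make these spectra into a tower under $S$.

**Proposition 7.1.** *For each $a$ and all large $n$, the unit $S\to M_a$ factors through $L_{K(n)}S$.*

Informally, Proposition 6.2 says that $L_{K(n)}S$ resembles a spectrum whose top cell is the unit, and we want to collapse onto that cell.

To do so we use hypercomplete $BP$-synthetic spectra [Ps, §4; BHS, Appendix A]. This is a stable symmetric monoidal category with a functor $\nu$ from $BP$-local spectra and a natural map $\tau:\Sigma^{0,-1}\mathbf X\to\mathbf X$. We need three facts.

1. There is an exact functor $\tau^{-1}$ to spectra with $\tau^{-1}\nu X=X$.
2. Modules over $\nu S/\tau$ form the derived category of $BP_*BP$-comodules, and $\nu X/\tau=BP_*X$. In particular, $[\mathbf X,\Sigma^{0,-j}\mathbf Y/\tau]=\operatorname{Ext}^{j,j}(\mathbf X/\tau,\mathbf Y/\tau)$.
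3. If $X$ is a homotopy $BP$-module, then $\nu X$ is $\tau$-complete.

*Proof of Proposition 7.1.* **The targets.** Put $\mathbf M_a=(\operatorname{Tot}_a\nu(P_a^{\wedge\bullet+1}))^\wedge_p$. It is $\tau$-complete. Its reduction $\mathbf M_a/\tau$ is the derived $p$-completion $\widehat Q_a$ of the complex $Q_a$ formed by the terms of degrees $0,\dots,a$ in the normalized complex of $BP_*P_a^{\wedge\bullet+1}$.

The ring $\pi_*P_a$ is Landweber exact and has graded global dimension $a$. By change of rings, each $BP_*(P_a\wedge X)$ has injective dimension at most $a$. So $Q_a$ is equivalent to a complex of injectives in degrees $[0,2a]$.

Let $K_a^j$ be the internal degree $j$ part of $R\operatorname{Hom}(BP_*,\widehat Q_a)$. It is the $p$-completed, truncated cobar complex of $P_a$. The full cobar complex computes $\operatorname{Ext}^{s,j}:=\operatorname{Ext}^{s,j}_{BP_*BP}(BP_*,BP_*)$ for $s<a$, because $p,v_1,\dots,v_a$ is a regular sequence [HoS]. These groups are finitely generated, so
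$$H^s(K_a^j)=\operatorname{Ext}^{s,j}\otimes\,\mathbb Z_p\quad(s\le a-2),\qquad H^s(K_a^j)=0\quad(s>a).\tag{7.1}$$

Since $\operatorname{Ext}^{s,j}=0$ for $s>j$, the complex $K_{a+3}^j$ is the sum of a complex in degrees $\le j$ and one in degrees $\ge a+2$. The second maps trivially to $K_a^j$, as $\mathbb Z$ has global dimension one. Hence:

$(*)$ *The map $K_{a+3}^j\to K_a^j$ factors through a derived $p$-complete complex in degrees $\le j$.*

**The source.** Fix $a$, and put $\ell=2a+1$ and $b=a+3\ell$. Take $n$ so large that Proposition 6.2 holds with $d=2b$. Put
$$\mathbf F=\operatorname{fib}(\nu S\to\operatorname{Tot}\nu E_n^\bullet),\qquad\text{so that}\qquad\mathbf F/\tau=\operatorname{fib}(BP_*\to\mathbb A_n).$$
Let $C_n$ be the internal degree zero part of $R\operatorname{Hom}(BP_*,\mathbf F/\tau)$. Proposition 6.2 has two consequences.

* The complex $C_n/p$ lies in degrees $\ge2$, and hence so does $(C_n)^\wedge_p$.
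* The cofibre of $C_n\otimes BP_*\to\mathbf F/\tau$, reduced mod $p$, lies in degrees $>2b$.

By the second fact and the bound on injective dimension, the map
$$\operatorname{Ext}^{j,j}(\mathbf F/\tau,\widehat Q_{a'})\to\operatorname{Hom}_{D(\mathbb Z)}(C_n,K_{a'}^j[j])$$
is injective for $a'\le b$ and $j\ge0$. By the first fact, $C_n$ has no nonzero map to a derived $p$-complete complex in degrees $\le0$. Together with $(*)$, this shows that
$$[\mathbf F,\Sigma^{0,-j}\mathbf M_{a'+3}/\tau]\to[\mathbf F,\Sigma^{0,-j}\mathbf M_{a'}/\tau]\quad\text{is zero for }a'\le b,\ j\ge0 .\tag{7.2}$$

**The obstruction.** Start with the composite $g_0:\mathbf F\to\nu S\to\mathbf M_b$. Suppose we have $g_j:\mathbf F\to\Sigma^{0,-j}\mathbf M_{b-3j}$. By (7.2), its image in $\Sigma^{0,-j}\mathbf M_{b-3j-3}$ has the form $\tau g_{j+1}$. After $\ell$ steps, the map $\mathbf F\to\mathbf M_a$ equals $\tau^\ell g_\ell$.

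But $[\mathbf F,\Sigma^{0,-\ell}\mathbf M_a]=0$. Indeed, by $\tau$-completeness the mapping spectrum is the limit of a tower with layers $\operatorname{map}(\mathbf F,\Sigma^{0,-j}\mathbf M_a/\tau)$, for $j\ge\ell$. The complex $\mathbf F/\tau$ lies in nonnegative degrees, so the $j$-th layer has homotopy only in degrees $\ge j-2a\ge1$.

Thus $\nu S\to\mathbf M_a$ extends over $\operatorname{Tot}\nu E_n^\bullet$, and hence over $\nu L_{K(n)}S$. Apply $\tau^{-1}$ and compose with the natural map $\tau^{-1}\mathbf M_a\to M_a$. ∎

**Proof of Theorem A.** We may assume $m\ge1$. By the Hopkins–Ravenel theorem, $L_mS$ is $E_m$-nilpotent [Ra, Chapter 8]. So $L_mS\to\operatorname{Tot}_aE_m^{\wedge\bullet+1}$ has a retraction for some $a\ge m$. For all large $n$, Proposition 7.1 then gives maps under $S_p$
$$L_{K(n)}S\to M_{a+3}\to M_a\to(L_mS)^\wedge_p .$$

It remains to remove the outer completion. The cofibre $V$ of $L_mS_p\to(L_mS)^\wedge_p$ is rational. In the Tot spectral sequence of $M_{a+3}$, classes of filtration greater than $a$ map to zero in $M_a$. By (7.1), the terms of filtration at most $a$ are finite, apart from the copy of $\mathbb Z_p$ coming from $\pi_0S_p$. So $M_{a+3}\to V$ is zero on homotopy groups, and is therefore null.

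We obtain a lift $L_{K(n)}S\to L_mS_p$. Its restriction to $S_p$ differs from the unit by a map factoring through $\Sigma^{-1}V$. Every map $S_p\to\Sigma^{-1}V$ extends over $L_{K(n)}S$, because $S_p\to L_{K(n)}S\to E_n$ is injective on rational homotopy. We can therefore correct the lift to a map under $S_p$. Applying $L_m$ gives the retraction. ∎

**Proof of Corollary B.** By chromatic convergence, $\pi_jX_{(p)}\to\{\pi_jL_mX\}_m$ is a pro-isomorphism for finite $X$ [Ra, §8.6]. Tensoring with $\mathbb Z_p$ shows that $\pi_jX_p\to\pi_jL_mX_p$ is injective for large $m$. By Theorem A, this map factors through $\pi_jL_{K(n)}X$ for all large $n$. This proves (2).

Let $\phi:\Phi\to S_p$ be the fibre of $S_p\to\prod_{n\in I}L_{K(n)}S$. By (2), applied to duals of finite spectra, $\phi$ is phantom. The spectrum $S_p$ is the Brown–Comenetz dual of the colimit of the Brown–Comenetz duals of the $S/p^i$, so it receives no nonzero phantom map. Hence $\phi=0$, and a retraction exists. Smashing it with $X$ proves (1).

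For (3), smash the composite $L_{K(n)}S\to L_mS_p\to L_{K(m)}S$ with $X$. ∎
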